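# The exact minimax rates of log-concave density estimation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the minimax risk of estimating a log-concave density on $\mathbb R^d$. In squared Hellinger loss it is $n^{-2/3}(\log n)^{1/3}$ for $d=2$ and $n^{-2/(d+1)}$ for $d\ge3$, and the maximum likelihood estimator attains it. In total variation it is $n^{-2/(d+4)}$. The same rates hold, with $k$ in place of $d$, for products of log-concave functions of unknown $k$-dimensional projections. This gives optimal rates for log-concave independent component analysis and for graphical models with log-concave potentials.

## 1. Introduction

All log-concave functions are taken to be upper semicontinuous. Let $\mathcal F_d$ be the class of log-concave densities on $\mathbb R^d$, and let $X_1,\dots,X_n$ be i.i.d. with density $f_0\in\mathcal F_d$, where $n\ge d+1$. Write
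$$h^2(f,g)=\int(\sqrt f-\sqrt g)^2,\qquad \ell_n(f)=\sum_{i=1}^n\log f(X_i).$$
The maximum likelihood estimator (MLE) over $\mathcal F_d$ exists almost surely [CSS]. See [Sa] for a recent survey.

### Previous results

For $d=1$ the minimax risk has order $n^{-4/5}$ in $h^2$ and $n^{-2/5}$ in $L_1$. To my knowledge, its order was not known for any $d\ge2$ in either loss. The best bounds were the following.

| Loss and dimension | Lower bound | Upper bound |
|---|---|---|
| $h^2$, $d=2,3$ | $n^{-2/(d+1)}$ [KS] | $n^{-2/(d+1)}\log n$ [KS] |
| $h^2$, $d\ge4$ | $n^{-2/(d+1)}$ [KS] | $n^{-2/(d+1)}\log n$ [KDR] |
| $L_1$, $d\ge2$ | $n^{-2/(d+4)}$ [KDR] | $n^{-2/(d+4)}(\log n)^{d(d+1)/(d+4)}$ [KDR] |

Kur, Dagan and Rakhlin [KDR] conjectured that the logarithm in the second row is redundant. The rate $n^{-2/(d+4)}$ was conjectured by Diakonikolas, Kane and Stewart [DKS].

Less was known for product models:

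- Samworth and Yuan [SY] proved consistency of the MLE in log-concave independent component analysis (ICA), without a rate.
- For orthogonal ICA under moment conditions, Kubal, Campbell and Robeva [KCR] gave an efficient estimator with $h^2$-rate $n^{-1/4}$ up to logarithms, improving to $n^{-1/2}$ under smoothness assumptions.
- Kubjas, Kuznetsova, Robeva, Semnani and Sodomaco [KKRSS] studied the class $\mathcal F_G$ of products of log-concave potentials over the cliques of a graph $G$. They proved consistency of the MLE when $G$ is a disjoint union of cliques, and did not consider rates.

### New results

Put
$$r_1(n)=n^{-4/5},\qquad r_2(n)=n^{-2/3}(\log n)^{1/3},\qquad r_k(n)=n^{-2/(k+1)}\quad(k\ge3).$$

**Theorem 1.** *With constants depending only on $d$,*
$$\inf_{\tilde f}\sup_{f_0\in\mathcal F_d}\mathbb E\,h^2(\tilde f,f_0)\asymp r_d(n),\qquad \inf_{\tilde f}\sup_{f_0\in\mathcal F_d}\mathbb E\,\|\tilde f-f_0\|_1\asymp n^{-2/(d+4)}.$$
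*The MLE attains the first rate.*

In particular, neither of the known Hellinger bounds in the plane was sharp.

Theorem 1 is the case $k=d$, $m=1$ of the next result. For $1\le k\le d$ and $m\ge d/k$, let $\mathcal F_{d,k,m}$ be the class of densities
$$f(x)=\prod_{j=1}^m\psi_j(A_jx),$$
where the matrices $A_j\in\mathbb R^{k\times d}$ and the log-concave functions $\psi_j:\mathbb R^k\to[0,\infty)$ are arbitrary and unknown.

**Theorem 2.** *With constants depending only on $d$ and $m$, the following hold.*

*(a) For every $f_0\in\mathcal F_{d,k,m}$,*
$$\mathbb E\sup\{h^2(f,f_0): f\in\mathcal F_{d,k,m},\ \ell_n(f)\ge\ell_n(f_0)-1\}\le C\,r_k(n).$$

*(b) The minimax risk over $\mathcal F_{d,k,m}$ has order $r_k(n)$ in $h^2$ and order $n^{-2/(k+4)}$ in $L_1$.*

Part (a) covers every exact or approximate MLE over any subclass containing $f_0$. Two cases deserve mention.

- The ICA densities $|\det W|\prod_j g_j((Wx)_j)$, with $g_j\in\mathcal F_1$, lie in $\mathcal F_{d,1,d}$. So the Samworth–Yuan estimator has rate $n^{-4/5}$ in every dimension, with no identifiability or smoothness assumption.
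- For every graph $G$ with clique number $\omega$, any approximate MLE over $\mathcal F_G$ has rate $r_\omega(n)$. This remains true if one also maximizes over all graphs with that clique number.

Both rates are minimax optimal (Section 4). The constants are not tracked. No claim is made about computation or about the $L_1$-optimality of the MLE.

The planar rate comes from a sharp entropy bound. Let $\mathcal C(K)$ be the class of concave functions $K\to[0,1]$, and let $N$ and $N_{[\,]}$ denote covering and bracketing numbers.

**Theorem 3.** *For every convex body $K$ in the unit disk and $0<\varepsilon\le1$,*
$$\log N_{[\,]}(\varepsilon,\mathcal C(K),L_2)\le C\varepsilon^{-1}\sqrt{\log(e/\varepsilon)}.$$
*If $K$ is the disk and $\varepsilon$ is small, then $\log N(\varepsilon,\mathcal C(K),L_2)\ge c\,\varepsilon^{-1}\sqrt{\log(e/\varepsilon)}$.*

The previous lower and upper bounds had orders $\varepsilon^{-1}$ and $\varepsilon^{-1}\log^{3/2}(1/\varepsilon)$ [GW].

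### Method

The framework is the idea of [KKRSS] that a product of log-concave functions can be handled one low-dimensional factor at a time. They trade affine terms between the log-factors until each is bounded (their Lemma 4.5), and they describe the support of the MLE as an intersection of convex cylinders (their Proposition 2.1). Their bound on the factors depends on the sample. Lemma 6 below is a uniform version. It reduces entropy calculations to dimension $k$ and writes $\sqrt f$ locally as a mixture of indicators of intersections of cylinders.

Three further ingredients give the exact logarithmic factors:

- for $k=2$, an inequality bounding the total oscillation of a concave function over all scales;
- for $k=3$, a class of majorants whose entropy integral converges;
- for $k\ge4$, the level-set method of [CDSS, KDR], applied to the square-root likelihood ratio of [vdG] instead of the log-likelihood ratio.

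The decompositions into cubes and dyadic levels follow [DW, KS].

## 2. Notation and cited results

Constants $c,C>0$ depend only on $d$ and $m$, and may change from line to line. We write $|S|$ for Lebesgue measure, $B$ for the closed unit ball of $\mathbb R^k$, $P$ for the law of $X_1$, and $P_n$ for the empirical measure. Expectations and probabilities are outer where necessary.

The *cost* of a finite family is the logarithm of its cardinality. The *size* of a bracket $[l,u]$ is $\|u-l\|_2$. A density is *isotropic* if it has mean zero and identity covariance.

**(F1) Envelope** (Fresen; see [KS, Sa]). Every isotropic $g\in\mathcal F_d$ satisfies $g(x)\le e^{b_0-a_0\|x\|}$, where $a_0,b_0>0$ depend only on $d$.

**(F2) Convex sets** [Br]. For $0<\rho\le1$ there is a list of pairs $K\subset O$ of compact convex subsets of $B$, possibly empty, with $|O\setminus K|\le\rho$, such that every compact convex $D\subset B$ satisfies $K\subset D\subset O$ for some pair. The list has cost at most $C\rho^{-(k-1)/2}$ if $k\ge2$, and $C\log(e/\rho)$ if $k=1$.

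We also use the standard bound $|D^{+\rho}\setminus D^{-\rho}|\le C\rho$, where $D^{+\rho}=D+\rho B$ and $D^{-\rho}=\{y:y+\rho B\subset D\}$.

**(F3) Concave functions** [GW, Theorems 1.1 and 1.5]. The concave functions from a simplex $S\subset\mathbb R^k$ to a given interval of length $a$ are covered by brackets of size $\eta|S|^{1/2}$ at cost $C(a/\eta)^{k/2}$. For every convex body $K\subset B$, we have $\log N(\varepsilon,\mathcal C(K),L_1)\le C\varepsilon^{-k/2}$.

**(F4) Random polytopes** [Gr, BL]. If $K_i$ is the convex hull of $i$ independent uniform points in a convex body $K\subset\mathbb R^3$, then $\mathbb E|K\setminus K_i|\le Ci^{-1/2}|K|$, with $C$ absolute.

**(F5) Likelihood ratios** [WS, Theorem 1]. There are absolute constants $c_1,\dots,c_4>0$ with the following property. Let $\mathcal P$ be a class of densities and let $H(u)=\log N_{[\,]}(u,\{\sqrt p:p\in\mathcal P\},L_2)$. If
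$$\int_0^{\sqrt2\,\varepsilon}\sqrt{H(u/c_3)}\,du\le c_4\sqrt n\,\varepsilon^2,$$
then, outside an event of probability at most $4e^{-c_2n\varepsilon^2}$, every $p\in\mathcal P$ with $h(p,f_0)\ge\varepsilon$ has $\ell_n(p)-\ell_n(f_0)<-c_1n\varepsilon^2$.

**(F6) Assouad's lemma** [vdV, Lemma 24.3]. Let the loss be $h^2$ or the $L_1$ distance, and consider densities $f_\sigma$, $\sigma\in\{0,1\}^N$. Suppose that $h^2(f_\sigma,f_{\sigma'})\le1/n$ at Hamming distance one, and that the loss between any two of them is at least $\alpha$ times their Hamming distance. Then the minimax risk over this family is at least $c\alpha N$.

**(F7) Minimum distance estimation** (Yatracos; see [DL, Chapters 6–7]). Given densities $p_1,\dots,p_N$, there is an estimator whose $L_1$ risk at any $f_0$ is at most $3\min_i\|p_i-f_0\|_1+C\sqrt{\log(2N)/n}$.

## 3. The upper bound in Theorem 3

We may replace $K$ by a convex body in its interior and use the bracket $[0,1]$ on the discarded set, whose area can be made arbitrarily small. So assume that $\partial K$ is $C^2$ with positive curvature and that all the functions are continuous on $K$.

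### Caps and cells

In the spirit of Dudley [Du], parametrize the boundary by $\gamma:\mathbb R/\mathbb Z\to\partial K$ so that arc length plus turning angle is proportional to the parameter. Their total over $\partial K$ is at most $4\pi$.

For a proper closed arc $I$, let $\operatorname{cap}(I)=\operatorname{conv}\gamma(I)$. This is the intersection of $K$ with a closed half-plane that meets $\partial K$ exactly in $\gamma(I)$. Hence disjoint arcs have disjoint caps.

If $\gamma(I)$ has length $l$ and turning angle $\theta$, then all its tangents make an angle at most $\theta$ with its chord. So the cap lies in an $l\times l\theta$ rectangle, and
$$|\operatorname{cap}(I)|\le(4\pi|I|)^3.\tag{1}$$

For $j\ge4$ and $i\in\mathbb Z/2^j\mathbb Z$, define
$$I_{j,i}=[i2^{-j},(i+2)2^{-j}],\qquad \Omega_j=K\setminus\bigcup_i\operatorname{cap}(I_{j,i}),\qquad R_{j,i}=\Omega_{j+1}\cap\operatorname{cap}(I_{j,i}).$$
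At each level, every parameter value is interior to some arc. Thus the closure of $\Omega_j$ misses $\partial K$, and is a convex polygon with at most $2^j$ sides.

Only seven arcs of level $j+1$ meet $I_{j,i}$. So $R_{j,i}$ is the intersection of $K$ with eight half-planes, and its closure misses $\partial K$. That closure is therefore a null set or a convex polygon with at most eight sides.

The set $\Omega_J$ is covered by $\Omega_4$ and the cells $R_{j,i}$ with $4\le j<J$. Indeed, for $x\in\Omega_J\setminus\Omega_4$, take the largest $j<J$ with $x\notin\Omega_j$. By (1),
$$|R_{j,i}|\le C8^{-j},\qquad |K\setminus\Omega_J|\le C4^{-J}.\tag{2}$$

### The oscillation inequality

**Lemma 4.** *Let $\varphi\in\mathcal C(K)$, and let $o_{j,i}$ be its oscillation on $R_{j,i}$, taken to be zero if the cell is empty. Then*
$$\sum_{j\ge4}\sum_i2^{-j}o_{j,i}\le60.$$

*Proof.* Put $M(I)=\max_{\operatorname{cap}(I)}\varphi$ and $F_j(t)=M([t-2^{-j},t+2^{-j}])$ for $j\ge2$. Then $1\ge F_2\ge F_3\ge\dots\ge0$.

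Let $x\in R_{j,i}$. Since $x$ is interior to $K$, a supergradient at $x$ gives a cap $\operatorname{cap}(I')$ that contains $x$ and on which $\varphi\le\varphi(x)$. The arc $I'$ meets $I_{j,i}$, because their caps meet. Since $x\in\Omega_{j+1}$, the arc $I'$ lies in no arc of level $j+1$, so $|I'|>2^{-j-1}$.

Choose a subarc of $I'$ of length $2^{-j-1}$ that meets $I_{j,i}$. Its middle half has length $2^{-j-2}$. Every $t$ in the middle half satisfies
$$[t-2^{-j-3},t+2^{-j-3}]\subset I',\qquad I_{j,i}\subset[t-2^{-j+2},t+2^{-j+2}].$$
For such $t$ we have $F_{j+3}(t)\le\varphi(x)\le M(I_{j,i})\le F_{j-2}(t)$.

Let $I^*_{j,i}$ be the $2^{-j-1}$-neighbourhood of $I_{j,i}$. Averaging over $t$ gives
$$0\le M(I_{j,i})-\varphi(x)\le2^{j+2}\int_{I^*_{j,i}}(F_{j-2}-F_{j+3}).$$
The right side does not depend on $x$, so it bounds $o_{j,i}$. For fixed $j$, the arcs $I^*_{j,i}$ cover almost every point three times. The sum in the lemma is therefore at most
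$$12\int_0^1\sum_{j\ge4}(F_{j-2}-F_{j+3}),$$
and the integrand telescopes to at most $5$. ∎

### The brackets

Fix $J\ge5$ and put $\eta_j=2^{j-J}$. For each nonempty cell $R_{j,i}$ with $j<J$, record the smallest interval with endpoints in $\eta_j\mathbb Z$ that contains $\varphi(R_{j,i})$. The set of possible records has cost at most
$$\sum_{j<J}2^{j+1}\log(2^{J-j}+1)\le C2^J.$$

Fix a record arising from some $\varphi$. Its intervals have lengths at most $o_{j,i}+2\eta_j$. Triangulate each cell and apply (F3) to get brackets of size $\eta_j|R_{j,i}|^{1/2}$ on that cell. By Lemma 4, their total cost is at most
$$C\sum_{j<J}\sum_i\frac{o_{j,i}+2\eta_j}{\eta_j}\le C2^J.$$

On $\Omega_4$ use brackets of size $2^{-J}$, at cost $C2^J$. Outside $\Omega_J$ use $[0,1]$. Where cells overlap, use the first one. By (2), the combined brackets have squared size at most
$$C4^{-J}+C\sum_{j<J}2^j\eta_j^2\,8^{-j}\le CJ4^{-J}.$$
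The smallest $J\ge5$ making this at most $\varepsilon^2$ has $2^J\le C\varepsilon^{-1}\sqrt{\log(e/\varepsilon)}$. This proves the upper bound. ∎

## 4. Lower bounds

### The planar construction

On the unit disk put $q(x)=-\sqrt{1-x^2}$ and $t=y-q(x)\in[0,2]$. The function $t$ is concave, and the map $(x,y)\mapsto(x,t)$ preserves area. For an integer $J\ge1$ let
$$\Phi=J^{-1}\log(t+4^{-J}).$$
This function is concave and $|\Phi|\le\log4$. Its curvature is spread over $J$ scales.

For a direction $\xi\in\mathbb R^2$ put $\zeta=\xi_2-q'(x)\xi_1$. If $G$ is a smooth function of $(x,t)$, its second derivative along $\xi$ in the original coordinates is
$$\partial_\xi^2G=G_{xx}\xi_1^2+2G_{xt}\xi_1\zeta+G_{tt}\zeta^2-q''G_t\xi_1^2.\tag{3}$$

For $1\le j\le J$ put $s=4^{-j}$ and consider the strip $\{|x|\le1/2,\ s\le t\le2s\}$. These strips are disjoint and lie in the open disk. On the $j$th strip, $1\le q''\le2$ and $t+4^{-J}\le3s$. So (3) gives
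$$-\partial_\xi^2\Phi\ge\frac1{9J}\Big(\frac{\xi_1^2}{s}+\frac{\zeta^2}{s^2}\Big).\tag{4}$$

Put $\rho=2^{(j-J)/2}\le1$. Since $\rho^2\sqrt s=2^{-J}$, we can place between $2^J/4$ and $2^J$ disjoint open $(x,t)$-rectangles of dimensions $\rho\sqrt s\times\rho s$ in the strip.

Fix a smooth $\beta$ with compact support in $(0,1)^2$, with $\int\beta=0$ and $\int\beta^2=1$. To the rectangle with lower left corner $(x_0,t_0)$ attach
$$g=\frac{\kappa\rho^2}{J}\,\beta\Big(\frac{x-x_0}{\rho\sqrt s},\frac{t-t_0}{\rho s}\Big),$$
where $\kappa>0$ is a small absolute constant. Then
$$\int g=0,\qquad\int g^2=\kappa^2J^{-2}\rho^6s^{3/2}=\kappa^2J^{-2}8^{-J}.$$
Also, (3) gives $|\partial_\xi^2g|\le C\kappa J^{-1}(\xi_1^2/s+\zeta^2/s^2)$.

Over all strips we obtain $N\asymp J2^J$ functions $g_1,\dots,g_N$ with disjoint supports. By (4), for small $\kappa$ all the functions
$$\Psi_\sigma=3+\Phi+\sum_l\sigma_lg_l,\qquad\sigma\in\{0,1\}^N,$$
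are concave on the disk. They take values in $[1,5]$ and have a common integral $Z$. Hence $f_\sigma=\Psi_\sigma/Z$, extended by zero, lies in $\mathcal F_2$, and
$$h^2(f_\sigma,f_{\sigma'})\asymp\kappa^2J^{-2}8^{-J}\,\|\sigma-\sigma'\|_1.$$

Take the smallest $J$ with $J^28^J\ge n$. Then $J^28^J\asymp n$ and $J\asymp\log n$. By (F6), the minimax $h^2$-risk over $\mathcal F_2$ is at least
$$\frac{cJ2^J}{n}=\frac{cJ^{1/3}(J^28^J)^{1/3}}{n}\asymp n^{-2/3}(\log n)^{1/3}.$$

For every large $J$, the Varshamov–Gilbert lemma gives $e^{cN}$ vectors $\sigma$ at mutual Hamming distance at least $N/8$. The corresponding functions $\Psi_\sigma/5$ are separated in $L_2$ by $c2^{-J}J^{-1/2}$. If this separation is comparable to $\varepsilon$, then $N\asymp\varepsilon^{-1}\sqrt{\log(e/\varepsilon)}$. This completes the proof of Theorem 3.

### The remaining lower bounds

For $k\ne2$, the lower bound $c\,r_k(n)$ over $\mathcal F_k$ is [KS, Theorem 1].

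The $L_1$ lower bound is also known [KDR], and we recall a proof. Take $\rho=cn^{-1/(k+4)}$ and $N\asymp\rho^{-k}$ disjoint cubes of side $\rho$ in $B$, with corners $x_l$. With a $k$-dimensional bump $\beta$ as above, normalize the concave functions
$$3-\|x\|^2+\kappa\rho^2\sum_l\sigma_l\,\beta((x-x_l)/\rho)$$
on $B$. Neighbours have $h^2\le C\kappa^2\rho^{k+4}\le1/n$. So (F6) applies with $\alpha\asymp\rho^{k+2}$ and gives risk at least $c\rho^2$.

Finally, for $g\in\mathcal F_k$ the density
$$g(x_1,\dots,x_k)\prod_{i>k}1_{[0,1]}(x_i)$$
lies in $\mathcal F_{d,k,m}$. It is an ICA density if $k=1$, and it lies in $\mathcal F_G$ if $\{1,\dots,k\}$ is a clique of $G$.

Any estimator of this density yields an estimator of $g$: simulate the uniform coordinates, take the marginal of the estimate, and average over the simulation. Marginalizing and averaging do not increase either loss. This proves the lower bounds in Theorem 2(b) and in its two applications.

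## 5. Reduction to bounded factors

The class $\mathcal F_{d,k,m}$, both losses and all likelihood ratios are invariant under invertible affine maps. In proving Theorem 2(a), we therefore assume that $f_0$ is isotropic.

**Lemma 5.** *There are $a,b>0$, depending only on $d$, such that with probability at least $1-C/n$, every $f\in\mathcal F_d$ with $\ell_n(f)\ge\ell_n(f_0)-1$ satisfies $f(x)\le e^{b-a\|x\|}$ for all $x$.*

*Proof.* Put $Y=(X,1)\in\mathbb R^{d+1}$. By (F1), $P(\log f_0)^2$ and $P\|Y\|^8$ are at most $C$. By Chebyshev's inequality, with probability at least $1-C/n$,
$$P_n\log f_0\ge-C,\qquad P_nYY^{\mathsf T}\succeq\tfrac12I,\qquad P_n\|Y\|^4\le C.$$
On this event, Hölder's inequality gives, for every unit vector $v$,
$$P_n|v\cdot Y|\ge\frac{(P_n|v\cdot Y|^2)^{3/2}}{(P_n|v\cdot Y|^4)^{1/2}}\ge c.$$

Write $f(x)=|\det T|\,g(Tx+s)$ with $g$ isotropic. Let $R$ be the largest norm of a row of the matrix $(T\ \ s)$. Then $P_n\|TX+s\|\ge cR$, so (F1) gives
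$$-C\le P_n\log f\le\log|\det T|+b_0-cR\le d\log R+b_0-cR.$$
Hence $R\le C$ and $|\det T|\ge c$. Thus $T$, $T^{-1}$ and $s$ are bounded, and (F1) gives the claim. ∎

Let $\mathcal E$ be the set of $f\in\mathcal F_{d,k,m}$ with $f(x)\le e^{b-a\|x\|}$ for all $x$. Everything below holds for any $a,b>0$ that depend only on $d$.

We use the following notation.

- $Q$ is the open cube of side $d^{-1/2}$ centred at $0$. Its translates $Q_z=z+Q$, $z\in d^{-1/2}\mathbb Z^d$, partition $\mathbb R^d$ up to a fixed null set, which we ignore.
- $\mathcal A$ is the set of $k\times d$ matrices with orthonormal rows. It has $\rho$-nets in operator norm of cost $C\log(e/\rho)$.
- $\mathcal L$ is the class of log-concave $u:\mathbb R^k\to[0,1]$ vanishing outside $B$.
- $\mathcal V$ is the class of functions $x\mapsto\prod_{j=1}^{m+d}u_j(A_jx)$ on $Q$, with $u_j\in\mathcal L$ and $A_j\in\mathcal A$.

By Fubini's theorem, for $A\in\mathcal A$ and $g\ge0$,
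$$\int_Qg(Ax)\,dx\le C\int_Bg.\tag{5}$$

**Lemma 6 (balancing the factors).** *If $f\in\mathcal F_{d,k,m}$ and $f\le M$ on $\overline{Q_z}$, where $M>0$, then $x\mapsto\sqrt{f(z+x)/M}$ belongs to $\mathcal V$.*

*Proof.* Translate so that $z=0$. The claim is trivial if $f$ vanishes on $Q$. Otherwise $f$ is positive on an open subset of $Q$, because $\{f>0\}$ is convex with nonempty interior.

The indicator of $\overline Q$ is a product of $d$ indicators of slabs. So
$$\log(f1_{\overline Q})=\sum_{j=1}^{m+d}\varphi_j,$$
where each $\varphi_j$ is concave, upper semicontinuous, and invariant under translation by a subspace $E_j$ of dimension $d-k$. The domains of the $\varphi_j$ have a common interior point.

The sum attains its maximum at some $x^*\in\overline Q$. By the subdifferential sum rule [R, Theorem 23.8], there are supergradients $s_j$ of $\varphi_j$ at $x^*$ with $\sum_js_j=0$. Invariance forces $s_j\perp E_j$. Therefore the functions
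$$\tilde\varphi_j(x)=\varphi_j(x)-\varphi_j(x^*)-s_j\cdot(x-x^*)$$
are concave, nonpositive and $E_j$-invariant. On $Q$ they sum to $\log f-\log f(x^*)$.

Choose $A_j\in\mathcal A$ with kernel $E_j$, and put $u_j(y)=\exp(\tilde\varphi_j(A_j^{\mathsf T}y)/2)\,1_B(y)$. Finally, absorb the constant $\sqrt{f(x^*)/M}\le1$ into $u_1$. ∎

Put $\mu_z=e^{-a\operatorname{dist}(0,Q_z)}\le1$. Then $\sum_z\mu_z^\tau<\infty$ for every $\tau>0$. By Lemma 6, each $f\in\mathcal E$ has a representation
$$f(z+x)=e^b\mu_z\,v_z(x)^2\quad(x\in Q),\qquad v_z\in\mathcal V.\tag{6}$$

## 6. Proof of Theorem 2(a) for $k\ge4$

Let $\mathcal S$ be the class of sets $Q\cap\bigcap_{j=1}^{m+d}A_j^{-1}(D_j)$, where $A_j\in\mathcal A$ and $D_j\subset B$ is compact and convex. Put $\alpha=(k-1)/2>1$.

**Brackets for $\mathcal S$.** If $\|A-A'\|\le\rho$ and $x\in Q$, then
$$A'x\in D^{-\rho}\ \Longrightarrow\ Ax\in D\ \Longrightarrow\ A'x\in D^{+\rho}\cap B.$$
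Take each $A_j'$ from a $\rho$-net of $\mathcal A$. Use (F2) to approximate $D_j^{-\rho}$ from inside and $D_j^{+\rho}\cap B$ from outside. By (5) with $\rho=c\eta$, for each $\eta\in(0,1]$ the class $\mathcal S$ has brackets $S^-\subset S\subset S^+\subset Q$ with $|S^+\setminus S^-|\le\eta$, at cost $C\eta^{-\alpha}$.

**Lemma 7.** *Suppose that $f_0\le\theta$ on a measurable set $W$. Then for every $z$,*
$$\mathbb E\sup_{S\in\mathcal S}(P_n-P)\big((z+S)\cap W\big)\le C\theta^{(k-1)/(k+1)}n^{-2/(k+1)}.$$

*Proof.* Write $\nu(S)=(P_n-P)((z+S)\cap W)$. The claimed bound equals $C\theta(n\theta)^{-1/(1+\alpha)}$. If $n\theta\le1$, it follows from $\mathbb EP_n(Q_z\cap W)\le\theta$.

Otherwise put $\eta_i=2^{-i}$ and choose $J\ge0$ with $\eta_J\asymp(n\theta)^{-1/(1+\alpha)}$. Let $S_0=Q$, and for $i\ge1$ let $S_i$ be an upper bracket of $S$ at accuracy $\eta_i$. Then
$$\nu(S)\le\theta\eta_J+\nu(Q)+\sum_{i=1}^J\big(\nu(S_i)-\nu(S_{i-1})\big).$$
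The $i$th increment is $P_n-P$ applied to one of at most $\exp(C\eta_i^{-\alpha})$ functions. Each is bounded by $1$ and has second moment at most $3\theta\eta_i$.

We have $\mathbb E\nu(Q)=0$. So Bernstein's maximal inequality [vdV, Lemma 19.33] bounds the expected supremum by
$$\theta\eta_J+C\sum_{i=1}^J\Big(\sqrt{\theta\eta_i^{1-\alpha}/n}+\eta_i^{-\alpha}/n\Big).$$
Since $\alpha>1$, both sums are dominated by their last terms. Since $\eta_J^{-\alpha}/n\asymp\theta\eta_J$, the total is at most $C\theta\eta_J$. ∎

Let $f\in\mathcal E$ satisfy $\ell_n(f)\ge\ell_n(f_0)-1$, and put $w=f_0^{-1/2}1_{\{f_0>0\}}$. The arithmetic–geometric mean inequality gives $P_n(w\sqrt f)\ge e^{-1/(2n)}\ge1-1/(2n)$. Also $P(w\sqrt f)=1-h^2(f,f_0)/2$. Hence
$$h^2(f,f_0)\le\frac1n+2(P_n-P)(w\sqrt f).\tag{7}$$

Write each factor of $v_z$ in (6) as $u_j=\int_0^11\{u_j\ge t_j\}\,dt_j$. This exhibits $v_z$ as an average of indicators of sets in $\mathcal S$. Also $w=\int_0^\infty1\{w>s\}\,ds$. Therefore
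$$(P_n-P)(w\sqrt f)\le e^{b/2}\sum_z\sqrt{\mu_z}\int_0^\infty\sup_{S\in\mathcal S}(P_n-P)\big((z+S)\cap\{w>s\}\big)\,ds.$$

On $\{w>s\}$ we have $f_0\le\min(e^{b_0},s^{-2})$. The proof of Lemma 7 bounds the supremum by finite maxima that are jointly measurable in $s$ and the sample, so Fubini's theorem applies. The right side has expectation at most
$$Cn^{-2/(k+1)}\int_0^\infty\min(e^{b_0},s^{-2})^{(k-1)/(k+1)}\,ds.$$
The integral is finite because $k>3$. Together with (7), Lemma 5 and $h^2\le2$, this proves Theorem 2(a) for $k\ge4$. ∎

## 7. Majorants and their entropy

For $0<\delta\le1$ put
$$H_1(\delta)=\delta^{-1/2},\qquad H_2(\delta)=\delta^{-1}\sqrt{\log(e/\delta)},\qquad H_3(\delta)=\delta^{-2}.$$
For $0<\varepsilon\le\delta$ put $H_k(\delta,\varepsilon)=H_k(\delta)(\delta/\varepsilon)^{3/2}$. Then
$$H_k(\lambda\delta,\lambda\varepsilon)\le\lambda^{-1/2}H_k(\delta,\varepsilon)\qquad(1\le\lambda\le1/\delta).\tag{8}$$
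To prove a bracketing bound $CH_k(\delta,\varepsilon)$ for all $\varepsilon\le\delta$, it suffices to construct brackets of size $C\varepsilon$ at that cost, since $\varepsilon$ can be rescaled.

**Lemma 8.** *Let $k\le3$, let $K\subset B$ be a convex body, and let $0<\delta\le1$. There is a measurable $K[\delta]\subset K$ with $|K\setminus K[\delta]|\le C\delta^2$ such that*
$$\log N_{[\,]}\big(\varepsilon,\mathcal C(K),L_2(K[\delta])\big)\le CH_k(\delta,\varepsilon)\qquad(0<\varepsilon\le\delta).$$

*Proof.* For $k\le2$ take $K[\delta]=K$. The claim follows from (F3) or Theorem 3, since $H_k(\varepsilon)\le H_k(\delta,\varepsilon)$.

For $k=3$ we use layers of simplices as in [GW], constructed by random insertion as in [CS]. Let $Y_1,Y_2,\dots$ be independent uniform points of $K$, and let $K_i=\operatorname{conv}(Y_1,\dots,Y_i)$. Start from the tetrahedron $K_4$, and join each new point to the facets visible from it. This triangulates every $K_i$. Each facet is used at most once, so the number of tetrahedra is at most one plus the number of facets ever created.

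The facets created at step $i$ are the facets of $K_i$ containing $Y_i$. A simplicial $3$-polytope has at most twice as many facets as vertices. By exchangeability and (F4), the expected number of facets created at step $i$ is at most
$$\frac6i\,\mathbb E\,\#\{\text{vertices of }K_i\}=6\,\mathbb P(Y_i\notin K_{i-1})\le Ci^{-1/2}.$$

Put $\Pi_0=\emptyset$ and $\Pi_j=K_{16^j}$ for $j\ge1$. Let $N_j$ be the number of tetrahedra in $\Pi_j$, and let $V_j=|K\setminus\Pi_j|$. We have shown that $\mathbb E(4^{-j}N_j+4^jV_j)\le C$.

Choose $J\ge1$ with $2^{-J}\asymp\delta$. Summing these expectations with weights $(J-j+1)^{-2}$ shows that some realization satisfies
$$4^{-j}N_j+4^jV_j\le C(J-j+1)^2\qquad(0\le j\le J).$$
Fix this realization and put $K[\delta]=\Pi_J$, so that $|K\setminus K[\delta]|\le C\delta^2$.

Let $\varepsilon_j=2^{(j-J)/6}\varepsilon$. On each tetrahedron $S$ added between $\Pi_{j-1}$ and $\Pi_j$, use brackets of size $\varepsilon_j(|S|/V_{j-1})^{1/2}$. The total squared size is at most $\sum_j\varepsilon_j^2\le C\varepsilon^2$. By (F3), the cost is at most
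$$C\sum_{j=1}^JN_jV_{j-1}^{3/4}\varepsilon_j^{-3/2}\le C2^{J/2}\varepsilon^{-3/2}\sum_{j=1}^J(J-j+2)^42^{-(J-j)/4}\le C\delta^{-1/2}\varepsilon^{-3/2}.$$
The last expression is $CH_3(\delta,\varepsilon)$. ∎

**Lemma 9 (one factor).** *Let $0<\delta\le1$.*

*(a) If $k\le3$, then to each $u\in\mathcal L$ one can assign $\bar u:B\to[0,1]$, with $\bar u\ge u$ and $\int_B(\bar u-u)\le C\delta^2$, so that*
$$\log N_{[\,]}(\varepsilon,\{\bar u:u\in\mathcal L\},L_2)\le CH_k(\delta,\varepsilon)\qquad(0<\varepsilon\le\delta).$$

*(b) For every $k$, $\log N(\delta^2,\mathcal L,L_1)\le C\delta^{-k}$.*

*Proof.* Put $\delta_i=2^{i/4}\delta$, and let $J\ge0$ be the largest integer with $\delta_J\le1$. Then $2^{-J}\le2\delta^4$. For $1\le i\le J$, choose pairs from the lists in (F2) with
$$K_i\subset\{u\ge2^{-i}\}\subset O_i,\qquad|O_i\setminus K_i|\le\delta_i^2.$$
Put $O_{J+1}=B$ and $W_i=O_i\setminus\bigcup_{l<i}O_l$ for $1\le i\le J+1$. These sets partition $B$, and $u\le2^{1-i}$ on $W_i$.

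The function $\varphi_i=1+i^{-1}\log_2u$ belongs to $\mathcal C(K_i)$. On $W_i\cap K_i$ we have $u=T_i(\varphi_i)$, where
$$T_i(s)=\min(2^{i(s-1)},2^{1-i})$$
is nondecreasing and has Lipschitz constant at most $i2^{1-i}$.

(a) Put $G_i=K_i[\delta_i]$, with $G_i=\emptyset$ if $K_i$ has empty interior or if $i=J+1$. Define $\bar u=u$ on $W_i\cap G_i$, and $\bar u=2^{1-i}$ on $W_i\setminus G_i$. Then $\bar u\ge u$ and
$$\int_B(\bar u-u)\le C\sum_{i\le J}2^{-i}\delta_i^2+C2^{-J}\le C\delta^2.$$

The choice of the pairs costs at most $C\sum_iH_k(\delta_i)\le CH_k(\delta)$. Given the pairs, bracket $\varphi_i$ on $G_i$ with size $2^{i/4}\varepsilon$ using Lemma 8, and apply $T_i$. The resulting brackets for $\bar u$ have squared size at most
$$\sum_ii^24^{1-i}2^{i/2}\varepsilon^2\le C\varepsilon^2.$$
By (8), their cost is at most $CH_k(\delta,\varepsilon)$.

(b) By (F3), choose $\varphi_i'$ with $\|\varphi_i-\varphi_i'\|_{L_1(K_i)}\le\delta_i^2$ from a family of cost $C\delta_i^{-k}$. Approximate $u$ by $T_i(\varphi_i')$ on $W_i\cap K_i$ for $i\le J$, and by zero elsewhere. The $L_1$ error is at most $C\sum_ii2^{-i}\delta_i^2+C2^{-J}\le C\delta^2$. The cost, including the choice of the pairs, is at most $C\sum_i\delta_i^{-k}\le C\delta^{-k}$. Rescaling $\delta$ finishes the proof. ∎

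**Lemma 10 (all factors).** *Let $0<\delta\le1$.*

*(a) If $k\le3$, then to each $f\in\mathcal E$ one can assign $\bar f$, with $f\le\bar f\le e^b\mu_z$ on every $Q_z$ and $\int(\bar f-f)\le C\delta^2$, so that*
$$\log N_{[\,]}\big(\varepsilon,\{\bar f^{1/2}:f\in\mathcal E\},L_2\big)\le CH_k(\delta,\varepsilon)\qquad(0<\varepsilon\le\delta).$$

*(b) For every $k$, $\log N(\delta^2,\mathcal E,L_1)\le C\delta^{-k}$.*

*Proof.* We first treat $v=\prod_ju_j(A_j\,\cdot)\in\mathcal V$. Put $\rho=\delta^2$, and choose $A_j'$ with $\|A_j-A_j'\|\le\rho$ from a net of $\mathcal A$. This costs $C\log(e/\delta)$. Define
$$u_j^+(y)=\max_{\|y'-y\|\le\rho}u_j(y'),\qquad u_j^-(y)=\inf_{\|y'-y\|\le\rho}u_j(y').$$
The function $u_j^+$ is log-concave, being a sup-convolution of log-concave functions. So $u_j^+1_B\in\mathcal L$.

For $t>0$ we have $\{u_j^\pm\ge t\}=\{u_j\ge t\}^{\pm\rho}$. Hence (F2) gives $\|u_j^+-u_j^-\|_1\le C\delta^2$. Moreover,
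$$u_j^-(A_j'x)\le u_j(A_jx)\le u_j^+(A_j'x)\qquad(x\in Q).\tag{9}$$
We repeatedly use (5) and the inequality $|\prod_ja_j-\prod_jb_j|\le\sum_j|a_j-b_j|$ for numbers in $[0,1]$.

(a) Let $\bar u_j$ be the majorant that Lemma 9(a) assigns to $u_j^+1_B$, and put $\bar v=\prod_j\bar u_j(A_j'\,\cdot)$. By (9), $\bar v\ge v$ and $\int_Q(\bar v-v)\le C\delta^2$. Clip the brackets for the $\bar u_j$ to $[0,1]$ and multiply them. This gives brackets for $\bar v$ of size $C\varepsilon$, at cost $CH_k(\delta,\varepsilon)$.

Now use the representation (6), and put $\delta_z=\mu_z^{-1/4}\delta$. If $\delta_z\le1$, let $\bar v_z$ be the majorant just constructed, with parameter $\delta_z$. Otherwise let $\bar v_z=1$. In both cases $\int_Q(\bar v_z-v_z)\le C\delta_z^2$. Define $\bar f(z+x)=e^b\mu_z\bar v_z(x)^2$. Then
$$\int(\bar f-f)\le C\sum_z\mu_z\delta_z^2\le C\delta^2.$$

On the cubes with $\delta_z>1$, the function $\bar f$ does not depend on $f$. On the finitely many others, bracket $\bar v_z$ with size $\mu_z^{-1/4}\varepsilon$. The resulting brackets for $\bar f^{1/2}$ have squared size at most $C\varepsilon^2\sum_z\mu_z^{1/2}\le C\varepsilon^2$. By (8), their cost is at most $CH_k(\delta,\varepsilon)\sum_z\mu_z^{1/8}\le CH_k(\delta,\varepsilon)$.

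(b) By (9), $v$ is within $C\delta^2$ of $\prod_ju_j(A_j'\,\cdot)$ in $L_1(Q)$. So Lemma 9(b) gives an $L_1$-cover of $\mathcal V$ by $[0,1]$-valued functions, with radius $C\delta^2$ and cost $C\delta^{-k}$.

Apply this to $v_z$ with parameter $\delta_z$ when $\delta_z\le1$, and approximate $v_z$ by zero otherwise. The error for $f$ is at most $C\sum_z\mu_z\delta_z^2\le C\delta^2$. The cost is at most $C\sum_z\delta_z^{-k}\le C\delta^{-k}$. Rescaling $\delta$ finishes the proof. ∎

## 8. Completion of the proof of Theorem 2

### Part (a) for $k\le3$

Take $\delta^2=r_k(n)$. Substitution shows that $H_k(\delta)\le Cn\delta^2$ for each of $k=1,2,3$.

For $f\in\mathcal E$, let $\bar f$ be the majorant from Lemma 10(a). Put $Z_f=\int\bar f\in[1,1+C\delta^2]$ and $p_f=\bar f/Z_f$. Then
$$h^2(f,p_f)\le\|f-p_f\|_1\le C\delta^2,\qquad\ell_n(p_f)\ge\ell_n(f)-Cn\delta^2.\tag{10}$$

Let $\mathcal P=\{p_f:f\in\mathcal E\}\cup\{f_0\}$. The functions $\bar f^{1/2}$ have a common envelope of $L_2$ norm at most $C$. Bracketing the scalar $Z_f^{-1/2}$ to accuracy $u\le\delta$ costs at most $\log(2+C\delta^2/u)\le C\delta/u$. So the entropy $H$ of $\mathcal P$ in (F5) satisfies
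$$H(u)\le Cn\delta^2\max\{1,(\delta/u)^{3/2}\}\qquad(u>0).$$
Consequently, for $t\ge1$,
$$\int_0^{\sqrt2\,t\delta}\sqrt{H(u/c_3)}\,du\le Ct\sqrt n\,\delta^2.$$

Choose a constant $t$ so large that (F5) applies with $\varepsilon=t\delta$, and so that $1+Cn\delta^2\le c_1nt^2\delta^2$, with $C$ as in (10). Since $n\delta^2\ge cn^{1/5}$, the exceptional event in (F5) has probability at most $C/n$.

Outside this event, let $f\in\mathcal E$ satisfy $\ell_n(f)\ge\ell_n(f_0)-1$. By (10), $\ell_n(p_f)-\ell_n(f_0)\ge-c_1nt^2\delta^2$. Hence $h(p_f,f_0)<t\delta$, and so $h(f,f_0)\le C\delta$. Lemma 5 and $h^2\le2$ now bound the expectation in Theorem 2(a) by $C\delta^2+C/n\le Cr_k(n)$. ∎

### The upper bounds in part (b)

**Hellinger loss.** Fix a sequence that is $L_1$-dense in $\mathcal F_{d,k,m}$. Some sequence of its members converges to $f_0$ almost everywhere. Hence the supremum of $\ell_n$ over the sequence is almost surely at least $\ell_n(f_0)$. It is finite by [CSS]. The first member within $1$ of this supremum is a measurable estimator, and by part (a) its risk is at most $Cr_k(n)$.

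**$L_1$ loss.** We may assume that $n$ is large. Standardize the second half of the sample using the empirical mean and covariance of the first half. By affine invariance, (F1) and Chebyshev's inequality, with probability at least $1-C/n$ the standardized density has mean of norm at most $1$ and covariance eigenvalues in $[1/2,2]$. By (F1), it then lies in $\mathcal E$ for suitable $a,b$ depending only on $d$.

By Lemma 10(b), $\mathcal E$ has an $\varepsilon$-net in $L_1$, consisting of densities, of cost $C\varepsilon^{-k/2}$. Apply (F7) to this net and the standardized observations, and transform back. The risk is at most
$$3\varepsilon+C\sqrt{\varepsilon^{-k/2}/n}+C/n.$$
Taking $\varepsilon=n^{-2/(k+4)}$ gives the claimed bound. Together with Section 4, this proves Theorem 2, and hence Theorem 1. ∎
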